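\documentclass[a4paper,11pt,reqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{assumption}[prop]{Assumption}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\title{Extinction times of interacting populations in random environment\\ and large deviations in the orthant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider any number of interacting species, with sizes of order $K$, in a non-degenerate random environment with light tails. When the densities come down from infinity, we prove that the first extinction occurs at a time $K^{p+o(1)}$. No stability condition is assumed. The exponent $p$ does not depend on the demographic noise and solves a shortest path problem on the faces of an orthant. It is also the critical negative moment of the stationary law of the infinite population. When $p>0$, the extinction time is asymptotically exponential and the quasi-stationary distributions converge. For two Lotka-Volterra competitors we obtain $p$ in closed form.

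The same estimates give a large deviation principle for stationary reflected Brownian motions with an exponential moment. We deduce that the conjecture of Avram, Dai and Hasenbein on these large deviations is true in dimension at most three and false in every higher dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

A finite population regulated by competition eventually dies out, and one wants to know when. In a constant environment, an attractor of the limiting dynamical system keeps a population of size $K$ alive for a time which is exponential in $K$, see \cite{FS,CCM}. In a fluctuating environment, a run of about $\log K$ bad periods is fatal, and a power of $K$ has been expected since \cite{Leigh,Lande}. We determine this power for a community of $d$ species. The basic example is the competitive Lotka-Volterra diffusion
\begin{equation}\label{LV}
dX^{(i)}_t=X^{(i)}_t\big(r-AX_t\big)_i\,dt+X^{(i)}_t\,d\xi^{(i)}_t+\sigma_i\sqrt{X^{(i)}_t/K}\,dB^{(i)}_t ,\qquad i=1,\dots,d,
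\end{equation}
where the Brownian motion $\xi$, with covariance $\Sigma$, is the environment and $B$ is the demographic noise. We write $T^K$ for the first time when a species disappears.

For $d=2$ and $\xi=0$, Bansaye \cite{B} described how (\ref{LV}) comes down from infinity. He gave the extinction time of competitive models in varying environment as the original motivation of that work. To our knowledge, the exponent has been identified so far for one species \cite{HQSY} (see also \cite{LP}) and for the extinction of a multitype epidemic as a whole \cite{PS}. In both cases extinction happens near the origin, where the dynamics is linear. In a community, each subset of the species has its own nonlinear dynamics, and the road to extinction may visit many of these subsets. The theory of stochastic persistence \cite{SBA,HN,Sch} gives sufficient conditions for coexistence when $K=\infty$, but it does not say how long a finite community lasts.

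Our main result (Theorem \ref{main}) reads
$$\frac{\log T^K}{\log K}\longrightarrow p=\sup\Big\{t\geq 0:\ \int \big(\min_i x_i\big)^{-t}\,\pi(dx)<\infty\Big\},$$
where $\pi$ is the stationary law on $(0,\infty)^d$ of the infinite population, and $p=0$ if there is none. It covers diffusions and individual-based models, competitive or not. To compute $p$, we work with logarithms of densities. A state in which the species of a set $J$ are common and the others are rare is then close to a face of the negative orthant. The moment Lyapunov exponents of the rare species define a cost for moving in this face, and $p$ is the least cost of a polygonal line from the origin to the unit sphere (Theorem \ref{stat}). For (\ref{LV}) with two species, this gives
\begin{equation}\label{two}
p=\min\left\{\frac{2(\mu\cdot\theta)^+}{\theta\cdot\Sigma\theta}\ :\ \theta=(1,0),\ (0,1),\ \Big(1,-\frac{A_{12}}{A_{22}}\Big),\ \Big(-\frac{A_{21}}{A_{11}},1\Big)\right\},
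\qquad \mu_i=r_i-\frac{\Sigma_{ii}}2 .
\end{equation}

When $K=\infty$, the logarithm of (\ref{LV}) is a Brownian motion pushed back by soft walls along the columns of $A$, as in \cite{OO}. Our results also apply to hard walls, that is, to reflected Brownian motions in an orthant. Avram, Dai and Hasenbein \cite{ADH} conjectured that their stationary laws always satisfy a large deviation principle, with a rate function given by a deterministic control problem. This was proved in \cite{Maj,DR} under conditions which make the reflection map single-valued and regular, and the planar tails are described in \cite{DM}. In Theorem \ref{rbm} we prove a large deviation principle for every reflection matrix, as soon as the stationary law has an exponential moment. We also show that the conjecture holds for $d\leq 3$ and that its rate function is wrong in general for $d\geq4$.

The cost on a face is constructed by superadditivity. This idea is due to Dupuis and Ellis \cite{DE}, and its link with spectral radii to Ignatiouk-Robert \cite{IR}. These works concern lattice processes on finite macroscopic time intervals. Here we need bounds which hold for all times and survive the demographic noise, and two arguments provide them. First, the moment Lyapunov exponents are strictly convex. As in Ishii's method for eikonal equations \cite{Ishii}, a fraction of the cost then has strictly negative drift on each face, which replaces any stability assumption. Second, a pigeonhole argument on finitely many time scales glues the faces together. Only weak convergence on bounded time intervals is then required of the finite population.

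Let us point out the limits of the results. The environment is renewed independently at each period and acts on the growth rates with a positive density. Switching between finitely many environments, as in \cite{BL,PS}, is thus not covered. We do not identify the factor $K^{o(1)}$.

\medskip\noindent{\bf Notation.}
We write $|\cdot|$ for the supremum norm, $\B=(-1,1)^d$, $(e_i)$ for the canonical basis and $A^*$ for the transpose of $A$. Products, inequalities, $\exp$ and $\log$ act coordinatewise. We set $y^+=y\vee0$ and $y^-=y\wedge 0$, so that $y^-\leq0$. For $J\subset\{1,\dots,d\}$, the vector $y_J$ is obtained from $y$ by cancelling the coordinates outside $J$, and $\R^J=\{y: y=y_J\}$, $\R^J_+=\{y\in\R^J: y\geq0\}$. Finally
$$E=[0,\infty)^d,\qquad O=(-\infty,0]^d,\qquad O_J=\{a\in O: a_J=0\},\qquad \rho(x)=\log(1+|x|).$$
The positive constants $c,C$ may change from line to line.

\medskip\noindent{\bf Outline of the paper.}
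Section \ref{inf} deals with the infinite population and defines $p$. Section \ref{fin} contains the estimates which are uniform in $K$ and the proofs of the general theorems. They are applied to competitive models in Section \ref{comp} and to reflected Brownian motions in Section \ref{refl}.

\section{Invasion exponents of infinite populations}\label{inf}

For each $x\in E$, let $q(x,\cdot)$ be a probability density on $\R^d$. Under $\p_x$, we set $S_0=0$ and
$$X_n=xe^{S_n},$$
where $S_{n+1}-S_n$ has density $q(X_n,\cdot)$ given the past. If $x_i=0$, then $S^{(i)}$ records the growth that species $i$ would have if it were present but rare.

\begin{assumption}\label{A}
(i) The function $q$ is continuous and positive on $E\times\R^d$.\\
(ii) For any $k\geq1$, $\sup_{x\in E}\E_x(|X_1|^k)<\infty$.\\
(iii) For any $k\geq 1$, there exists $m\geq0$ such that $\sup_{x\in E}e^{-m\rho(x)}\E_x(e^{k|S_1|})<\infty$.
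\end{assumption}

\noindent Point $(ii)$ is the coming down from infinity. Let $\zeta_n=|S_n-S_{n-1}|+\rho(X_n)$. For any $k\geq1$, there exist $m_k,C_k\geq0$ such that
\begin{equation}\label{mom}
\E_x\exp\Big(k\sum_{j=1}^n\zeta_j+m_k\rho(X_n)\Big)\leq \exp\big(C_kn+m_k\rho(x)\big)\qquad(x\in E,\ n\geq0).
\end{equation}
Indeed, let $2m_k$ be the exponent given by $(iii)$ for $2k$. The case $n=1$ follows from $(ii)$ and the Cauchy-Schwarz inequality, and the general case from the Markov property.

\subsection{Large deviations on a face}

Fix a set $J$ of resident species. For $y\in\R^d$, let $\p^J_y$ be the law of the Markov chain $Y_n=y+S_n$ when $x=(e^y)_J$. Its transitions are invariant under translation by $\R^{J^c}$.

There exist $\kappa>0$ and, for each $R\geq1$, $c_R>0$ such that the transition densities of $Y$ satisfy
\begin{equation}\label{steer}
p^J_t(u,u')\geq c_Re^{-\kappa t}\qquad\text{whenever } u_J,u'_J\leq R\text{ and } t\geq|u-u'|+3 .
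\end{equation}
To see this, force $Y_1,\dots,Y_{t-1}$ to lie in unit balls with equally spaced centers on the segment from $u-u_J^+$ to $u'-(u'_J)^+$, and use Assumption \ref{A} $(i)$. Only the first and last steps involve $R$.

For $w\in\R^{J^c}$, set $\alpha_n(w)=\inf_{y\in\overline\B}\p^J_y(Y_n\in w+\B)$. Then $\alpha_{n+n'}(w+w')\geq\alpha_n(w)\alpha_{n'}(w')$, so we can define
\begin{equation}\label{defI}
I_J(v)=\lim_{n\to\infty}-\frac1n\log\alpha_n(nv)=\inf_{n\geq1}-\frac1n\log\alpha_n(nv)\qquad(v\in\R^{J^c}).
\end{equation}
This function is non-negative, locally bounded and midpoint convex. It is thus convex and continuous.

\begin{lem}\label{face}
For any $H,\e>0$, there exists $\eta>0$ such that for $n$ large enough,
$$\p^J_y\big(|Y_n-y-nv|\leq\eta n\big)\leq e^{-n(I_J(v)-\e)}$$
for all $y\in\R^d$ and $v\in\R^{J^c}$ with $|y_J|\leq\eta n$ and $|v|\leq H$.
\end{lem}

\begin{proof}
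We may assume that $y=y_J$. Let $M=\max_{|v|\leq H}I_J(v)$ and $\delta\in(0,1/4)$. Set $k=(M+2)/\delta$, choose $\eta\in(0,\delta)$ such that $(C_k+m_k)\eta\leq1$, and let $s=\lfloor\eta n\rfloor$. By (\ref{mom}) and Assumption \ref{A} $(ii)$, outside an event of probability at most $Ce^{-(M+1)n}$,
$$\zeta_1+\dots+\zeta_s\leq\delta n\qquad\text{and}\qquad\zeta_{n-s+1}+\dots+\zeta_n\leq\delta n .$$
In that case, with $R=3\delta/\eta$ and $n$ large, we find $i\in[2,s]$ and $j\in(n-s,n]$ such that $\zeta_{i-1}+\zeta_i\leq R$ and $\zeta_j\leq R$. On the event of the lemma, we then have $Y_i\in\Gamma$ and $Y_j\in nv+\Gamma$, where $\Gamma=\{u: u_J\leq R,\ |u|\leq3\delta n\}$. Since $q$ is bounded on $\{\rho(x)\leq R,\ |z|\leq R\}$, the probability to be estimated is at most
$$Ce^{-(M+1)n}+C\sum_{i,j}\int_\Gamma\p^J_u(Y_{j-i}\in nv+\Gamma)\,du .$$
Let $t=\lceil5\delta n\rceil$ and $n'=n+2t$. We use (\ref{steer}) to go from $\overline\B$ to $du$ in $t+i$ steps, and from $nv+\Gamma$ to $nv+\B$ in $t+n-j$ steps. This bounds each integral by
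$$Ce^{12\kappa\delta n}\alpha_{n'}(nv)\leq C\exp\big(12\kappa\delta n-nI_J(nv/n')\big).$$
The constant $\kappa$ does not depend on $\delta$, and $|nv/n'-v|\leq11\delta H$. We conclude by choosing $\delta$ small.
\end{proof}

The Legendre transform $\Lambda_J(\theta)=\sup_v\{\theta\cdot v-I_J(v)\}$, defined for $\theta\in\R^{J^c}$, is the moment Lyapunov exponent of the rare species.

\begin{lem}\label{conv}
The function $\Lambda_J$ is finite and strictly convex, $\Lambda_J(0)\leq0$, and
\begin{equation}\label{Lam}
\Lambda_J(\theta)=\lim_{n\to\infty}\frac1n\log\E^J_0\big(e^{\theta\cdot Y_n};\ |(Y_n)_J|<1\big).
\end{equation}
\end{lem}

\begin{proof}
By (\ref{mom}), $I_J(v)\geq k|v|-C_k$ for every $k$, so $\Lambda_J$ is finite. Moreover $\Lambda_J(0)=-\min I_J\leq0$. The lower bound in (\ref{Lam}) comes from (\ref{defI}). With $k=d|\theta|+1$, (\ref{mom}) shows that the event $\{\zeta_1+\dots+\zeta_n>Hn\}$ contributes at most $Ce^{(C_k-H)n}$ to the expectation. We fix $H$ so large that this is negligible. The rest is covered by a bounded number of events $\{|Y_n-nv|\leq\eta n\}$, and Lemma \ref{face} gives the upper bound.

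Say that step $j$ is regular if $\rho(X_{j-1})\leq8H$ and $|Y_j-Y_{j-1}|\leq8H$. When $\zeta_1+\dots+\zeta_n\leq Hn$, at most $1+n/4$ steps are irregular. So (\ref{Lam}) remains true if we restrict the expectation to the event $G_n$ that $|(Y_n)_J|<1$ and at least $n/2$ steps are regular.

Condition on the path of $Y_J$ and on the set of regular steps. The increments $Z=(Y_j-Y_{j-1})_{J^c}$ become independent. For a regular step, $Z$ is carried by $[-8H,8H]^{J^c}$, where its density is bounded below by a positive constant. Let $\theta'\in\R^{J^c}$ be non-zero. With $Z'$ an independent copy of $Z$,
$$\E(e^{(\theta+\theta')\cdot Z})\,\E(e^{(\theta-\theta')\cdot Z})=\E\big(e^{\theta\cdot(Z+Z')}\cosh(\theta'\cdot(Z-Z'))\big).$$
This is at least $\E(e^{\theta\cdot Z})^2$ for every step, and at least $e^{c}\,\E(e^{\theta\cdot Z})^2$ for a regular step, with a fixed $c>0$. We multiply over the steps and integrate over $G_n$ using the Cauchy-Schwarz inequality. This yields $2\Lambda_J(\theta)\leq\Lambda_J(\theta+\theta')+\Lambda_J(\theta-\theta')-c/2$.
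\end{proof}

\subsection{Cost of a path and stationary distribution}

The cost of a displacement $v\in\R^{J^c}$ in the face $O_J$ is
\begin{equation}\label{defs}
s_J(v)=\inf_{t>0}tI_J(v/t)=\max\{\theta\cdot v:\ \Lambda_J(\theta)\leq0\}.
\end{equation}
The two expressions agree because the first one is finite and sublinear. It is therefore the support function of the compact set of those $\theta$ such that $\theta\cdot v\leq I_J(v)$ for all $v$. For $a,b\in O$, let
$$D(a,b)=\inf\sum_{k=1}^ns_{J_k}(a_k-a_{k-1}),$$
where the infimum runs over all finite sequences $a=a_0,\dots,a_n=b$ and all sets $J_k$ such that $a_{k-1},a_k\in O_{J_k}$. The function $D$ is non-negative and positively homogeneous. It satisfies the triangle inequality, and $D(a,b)\leq s_\varnothing(b-a)\leq C|b-a|$. We set
\begin{equation}\label{defp}
V(a)=D(0,a),\qquad p=\min\{V(a):\ a\in O,\ |a|=1\}\in[0,\infty).
\end{equation}

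\begin{thm}\label{stat}
Under Assumption \ref{A}, $p>0$ if and only if $X$ has an invariant probability $\pi$ on $(0,\infty)^d$ such that $\int(\min_ix_i)^{-t}\pi(dx)<\infty$ for some $t>0$. In that case $\pi$ is unique and $p$ is the supremum of these $t$. Moreover, under $\pi$, $L^{-1}\log X_0$ satisfies a large deviation principle with speed $L$, whose rate function is $V$ on $O$ and $+\infty$ elsewhere.
\end{thm}

\noindent The proof is given in Section \ref{proofs}. Our Lyapunov functions will be built from the following class.

\begin{defi}
A function $W:O\to\R$ is admissible if it is positively homogeneous and $W(b)-W(a)\leq D(a,b)$ for all $a,b\in O$.
\end{defi}

\noindent Admissible functions are Lipschitz. Both $V$ and $-D(\cdot,0)$ are admissible.

\begin{lem}\label{strict}
Let $W$ be admissible, $\beta\in(0,1)$ and $\gamma>0$. There exists $\lambda>0$ such that
$$\beta\big(W(a+tv)-W(a)\big)\leq t\big(I_J(v)-5\lambda\big)$$
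for all $J$ and $t>0$, whenever the segment $[a,a+tv]$ lies in $\{b\in O_J: |W(b)|>\gamma|b|/2\}$.
\end{lem}

\begin{proof}
Let $b$ be a relative interior point of this set where $W|_{O_J}$ is differentiable, with gradient $\theta\in\R^{J^c}$. Admissibility gives $\theta\cdot v\leq I_J(v)$ for all $v$, that is $\Lambda_J(\theta)\leq0$. Homogeneity gives $\theta\cdot b=W(b)$, so $|\theta|\geq\gamma/(2d)$. These two conditions define a compact set, on which $\Lambda_J(\beta\theta)<0$ by Lemma \ref{conv}. Thus $\Lambda_J(\beta\theta)\leq-5\lambda$ for some fixed $\lambda>0$, and $\beta\theta\cdot v\leq I_J(v)-5\lambda$. By the theorems of Rademacher and Fubini, this can be integrated along almost every small translate of the segment into the interior of the face. The result follows by continuity.
\end{proof}

\section{Uniform estimates for finite populations}\label{fin}

For $K\geq1$, we consider a Markov chain $X^K$ on a Borel subset $E^K$ of $E$, and we set
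$$T^K=\inf\{n\geq0:\ \min_iX^{K,(i)}_n=0\},\qquad Y_n=\log(X^K_n+1/K).$$
We identify a state $x$ with $y=\log(x+1/K)$.

\subsection{Main result}

\begin{assumption}\label{B}
(i) If $K\to\infty$, $x^K\to x\in E$ and $K\min_ix^K_i\to\infty$ along a sequence, then the law of $Y_1-Y_0$ under $\p_{x^K}$ converges weakly to $q(x,z)dz$.\\
(ii) The bounds of Assumption \ref{A} (ii)--(iii) hold for $X^K_1$ and $Y_1-Y_0$, uniformly in $K$.\\
(iii) For any $R>0$, $\inf\{\p_x(T^K\leq1):\ K\geq1,\ x\in E^K,\ K\min_ix_i\leq R\}>0$.\\
(iv) There exist $c>0$ and probability measures $\chi_K$ such that $\p_y(Y_1\in\cdot)\geq c\chi_K$ for all large $K$ and all states $y\in\B$.
\end{assumption}

\noindent Point $(i)$ is a law of large numbers, and $(iii)$ says that a few individuals may all die. Point $(iv)$ is used only for the exponential law below.

\begin{thm}\label{main}
Let Assumptions \ref{A} and \ref{B} hold, let $p$ be given by (\ref{defp}), and let $K\to\infty$.

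(i) We have $\sup_{x\in E^K}\E_x(T^K)\leq K^{p+o(1)}$. If $|\log x^K|=o(\log K)$, then under $\p_{x^K}$,
$$\frac{\log T^K}{\log K}\longrightarrow p\quad\text{in probability}.$$

(ii) If $p>0$, there exists $b_K=K^{p+o(1)}$ such that $T^K/b_K$ converges in law under $\p_{x^K}$ to a standard exponential variable, whenever $x^K$ converges in $(0,\infty)^d$.

(iii) If $p>0$ and $\nu_K$ is a quasi-stationary distribution which charges $\{y\in\B\}$, that is a probability with $\p_{\nu_K}(X^K_1\in\cdot,\ T^K>1)=e^{-\lambda_K}\nu_K$, then $\lambda_K=K^{-p+o(1)}$ and $\nu_K$ converges weakly to $\pi$.
\end{thm}

We prove Theorems \ref{stat} and \ref{main} together. The value $K=\infty$ now stands for the chain of Section \ref{inf} on $(0,\infty)^d$, and we drop the superscript of $X^K$. Note that (\ref{mom}) holds uniformly in $K\in[1,\infty]$, with $\zeta_n=|Y_n-Y_{n-1}|+\rho(X_n)$, and that
$$|y^+|\leq\rho(x)\leq|y^+|+1,\qquad |y^-|\leq\log K .$$
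We introduce the boundary layer, which is empty for $K=\infty$, and its hitting time:
$$\partial_R=\{y:\ \min_iy_i<R-\log K\},\qquad\tau_R=\inf\{n\geq0:\ Y_n\in\partial_R\}\leq T^K.$$
Consider a sequence of values of $K$ and of initial states such that $x$ converges in $E$ and $y\notin\partial_R$ with $R\to\infty$. By Assumptions \ref{A} $(i)$ and \ref{B} $(i)$ and induction on $\ell$,
\begin{equation}\label{weak}
(Y_n-Y_0)_{n\leq\ell}\ \text{ converges in law to }\ (S_n)_{n\leq\ell}\ \text{ under }\p_{\lim x}.
\end{equation}
By compactness, any strict lower bound on the limiting probability of an open set is thus inherited outside $\partial_R$ for $R$ large, uniformly for bounded $x$. The same is true of strict upper bounds for closed sets.

\subsection{Following a polygonal line}

\begin{lem}\label{lower}
Let $R_0\geq1$, $b\in O$ and $\e>0$. There exist $R\geq1$ and $C$ such that the following holds for $L$ large enough. For any $K\in[1,\infty]$ and any state $y$ with $|y^+|\leq R_0$ and $|y^-|\leq L$, there exists $n\leq CL$ such that
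$$\p_y\big(Y_n\in Lb+\B\ \text{ or }\ \tau_R\leq n\big)\geq\exp\big(-D(y^-,Lb)-\e L\big).$$
\end{lem}

\begin{proof}
We use two kinds of moves, both provided by (\ref{weak}). First, there exists $c>0$, depending only on $R_0$ and $q$, such that for $R$ large,
\begin{equation}\label{short}
\p_y(Y_1\in u+\B)\geq c\qquad\text{if } y\notin\partial_R,\ |y^+|\leq R_0,\ |u-y|\leq R_0+2 .
\end{equation}
Second, given $J$, $v\in\R^{J^c}$ and $\e'>0$, choose $\ell$ such that $\alpha_\ell(\ell v)>e^{-\ell(I_J(v)+\e')}$. For $R$ large,
\begin{equation}\label{long}
\p_y(Y_\ell\in u+\ell v+\B)\geq e^{-\ell(I_J(v)+\e')}
\end{equation}
if $y\notin\partial_R$, $y\in u+\B$, $u\in O_J$ and $u_i\leq-R$ for all $i\notin J$.

Let $\delta>0$, and take $a$ in a fixed finite $\delta$-net of $O\cap\overline\B$ with $|y^--La|\leq\delta L$. Choose a polygonal line $(a_k,J_k)$ from $a$ to $b$, and times $t_k$, such that $\sum_kt_kI_{J_k}(v_k)\leq D(a,b)+\delta$, where $v_k=(a_k-a_{k-1})/t_k$. Let $\e'=\delta/\sum_kt_k$.

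We follow the $k$-th segment by starting near $La_{k-1}-R\sum_{i\notin J_k}e_i$ and making $\lfloor Lt_k/\ell\rfloor$ moves (\ref{long}). This ends at a bounded distance from $La_k$. Reaching the first segment, joining the successive segments and entering $Lb+\B$ require $\delta L+O(1)$ moves (\ref{short}) in total, with centers in $O$. Each lower bound applies as long as $\partial_R$ has not been visited. By the Markov property, the probability of the lemma is at least $c^{\delta L+O(1)}e^{-L(D(a,b)+2\delta)}$. Since $D$ is Lipschitz, it remains to take $\delta$ small.
\end{proof}

\subsection{Gluing the faces}

The next estimate is the core of the proof. It holds for all times, although it uses (\ref{weak}) only for finitely many values of $\ell$.

\begin{prop}\label{upper}
Let $W$ be admissible, $\beta\in(0,1)$ and $\gamma>0$. There exist positive constants $\lambda,R,C,m$ such that for all $K\in[1,\infty]$, all initial states and all $n\geq0$,
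$$\E_y\big(e^{\beta W(Y_n^-)};\ n\leq\tau_{\mathcal D}\big)\leq C\exp\big(\beta W(y^-)+m\rho(x)-\lambda n\big),$$
where $\tau_{\mathcal D}$ is the exit time of $\mathcal D=\{y\notin\partial_R:\ |y^-|\geq R,\ |W(y^-)|\geq\gamma|y^-|\}$.
\end{prop}

\begin{proof}
Take $\lambda$ from Lemma \ref{strict}. Let $k-1$ be a Lipschitz constant of $W$, and set $m=m_k$, $H=C_k+3\lambda$ and $\Phi_n=\beta W(Y^-_n)+m\rho(X_n)$. By (\ref{mom}),
\begin{equation}\label{crude}
\E_y\exp\big(\Phi_\ell-\Phi_0+\zeta_1+\dots+\zeta_\ell\big)\leq e^{C_k\ell}\qquad(\ell\geq0).
\end{equation}
Choose $\eta\in(0,H]$ such that $(3k+m)\eta\leq\lambda$ and such that Lemma \ref{face} holds for every $J$, with $\e=\lambda$ and with $2\eta$ in place of $\eta$. Let $\mathcal V_J$ be a finite $\eta$-net of $\{v\in\R^{J^c}:|v|\leq H\}$. By (\ref{weak}), for every large $\ell$ there exists $r(\ell)\geq2H\ell$ such that
\begin{equation}\label{block}
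\p_y\big(|Y_\ell-y-\ell v|\leq2\eta\ell\big)\leq2e^{-\ell(I_J(v)-\lambda)}\qquad(v\in\mathcal V_J)
\end{equation}
whenever $y\notin\partial_{r(\ell)}$, $|y_J|\leq\eta\ell$ and $y_i<-r(\ell)$ for all $i\notin J$.

Say that a time $t$ is $\ell$-ambiguous if $|Y^{(i)}_t|\in(\eta\ell,r(\ell)]$ for some $i$. Let $\chi$ be the indicator of the event that $0$ or $\ell$ is $\ell$-ambiguous. We claim that for $\ell$ large, and then $R$ large in terms of $\ell$,
\begin{equation}\label{claim}
\E_y\exp\big(\Phi_\ell-\Phi_0-H\ell\chi\big)\leq e^{-2\lambda\ell}\qquad(y\in\mathcal D).
\end{equation}
By (\ref{crude}), the event $\{\chi=1\}\cup\{\zeta_1+\dots+\zeta_\ell>H\ell\}$ contributes at most $e^{-3\lambda\ell}$. On the complementary event, $|Y_\ell-y|\leq H\ell$ and $|y^+|\leq\zeta_1\leq H\ell$. Let $J=\{i:|y_i|\leq\eta\ell\}$. As neither $0$ nor $\ell$ is ambiguous, $y_i<-r(\ell)$ and $Y_\ell^{(i)}<0$ for $i\notin J$, while $|(Y_\ell)_J|\leq\eta\ell$. So the event in (\ref{block}) occurs for some $v\in\mathcal V_J$. With $a=y_{J^c}$, we have
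$$|y^--a|\leq\eta\ell,\qquad|Y^-_\ell-a-\ell v|\leq2\eta\ell,\qquad\rho(X_\ell)\leq\eta\ell+1 .$$
The segment $[a,a+\ell v]$ lies in $O_J$, within distance $2H\ell$ of $y^-$. For $R$ large, Lemma \ref{strict} therefore applies to it and gives
$$\Phi_\ell-\Phi_0\leq\ell(I_J(v)-5\lambda)+(3k+m)\eta\ell+m\leq\ell(I_J(v)-4\lambda)+m .$$
By (\ref{block}), the complementary event contributes at most $2e^m\,\#\mathcal V_J\,e^{-3\lambda\ell}$. This proves (\ref{claim}).

We now choose the time scale according to the trajectory. Fix an integer $N\geq2dH/\lambda$, large integers $\ell_1<\dots<\ell_N$ such that $\eta\ell_{j+1}\geq r(\ell_j)$, and $R$ such that (\ref{claim}) holds for all of them. For $0\leq s<\ell_j$, consider the blocks $[t,t+\ell_j]\subset[0,n]$ with $t\equiv s$ modulo $\ell_j$. Let $N_{j,s}$ be the number of these blocks which have an $\ell_j$-ambiguous endpoint. We apply (\ref{claim}) to each block and (\ref{crude}) to the two incomplete blocks at the ends, and get
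\begin{equation}\label{grid}
\E_y\big(e^{\Phi_n-H\ell_jN_{j,s}};\ n\leq\tau_{\mathcal D}\big)\leq Ce^{\Phi_0-2\lambda n}.
\end{equation}
The intervals $(\eta\ell_j,r(\ell_j)]$ are disjoint, so each time is ambiguous for at most $d$ scales. Hence $\sum_{j,s}N_{j,s}\leq2d(n+1)$, and every trajectory admits a pair $(j,s)$ such that
$$H\ell_jN_{j,s}\leq2dH(n+1)/N\leq\lambda(n+1).$$
Summing (\ref{grid}) over the finitely many pairs $(j,s)$ completes the proof.
\end{proof}

\begin{cor}\label{drift}
If $p>0$, then for any $\beta\in(0,1)$ there exist $\lambda,R,C,m>0$ such that for all $K\in[1,\infty]$, all initial states and all $n\geq0$,
$$\E_y\big(e^{\beta V(Y^-_n)};\ n\leq\tau_R\big)\leq C+C\exp\big(\beta V(y^-)+m\rho(x)-\lambda n\big).$$
\end{cor}

\begin{proof}
Take $W=V$ and $\gamma=p$, so that $\mathcal D=\{y\notin\partial_R:|y^-|\geq R\}$. We decompose according to the last time $j<n$ when $|Y^-_j|<R$. If there is none, Proposition \ref{upper} applies directly. Otherwise we apply it at time $j+1$ and use (\ref{crude}) for the preceding step. The corresponding term is at most $Ce^{-\lambda(n-j)}\E_y(e^{m\rho(X_j)})$. For $j\geq1$, this expectation is bounded thanks to the coming down from infinity.
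\end{proof}

\subsection{Proofs of Theorems \ref{stat} and \ref{main}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{stat}]
Here $K=\infty$. As $q$ is positive, there is at most one invariant probability $\pi$ on $(0,\infty)^d$, and it charges $\{y\in\B\}$. When it exists, we integrate Lemma \ref{lower} over $y\in\B$ and sum over $n\leq CL$ to get
\begin{equation}\label{ldlow}
\liminf_{L\to\infty}\frac1L\log\pi(y\in Lb+\B)\geq-V(b)\qquad(b\in O).
\end{equation}
In particular $\int(\min_ix_i)^{-t}\pi(dx)=\infty$ for every $t>p$.

Conversely, let $p>0$. Since $V(a)\geq p|a|$, Corollary \ref{drift} and Assumption \ref{A} $(ii)$ show that the laws of $Y_n$ are tight on $\R^d$. The Krylov-Bogoliubov argument and Fatou's lemma yield an invariant probability with
$$\int e^{\beta V(y^-)}d\pi<\infty\quad(\beta<1),\qquad\int e^{k|y^+|}d\pi<\infty\quad(k\geq1).$$
This gives the negative moments of order $t<p$ and, by Markov's inequality, the large deviation upper bound. The lower bound is (\ref{ldlow}).
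\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Set $L=\log K$ and fix $\e>0$. We first show that, for some $R,C$ and all large $K$,
\begin{equation}\label{hit}
\inf_{x\in E^K}\p_x(\tau_R\leq CL)\geq cK^{-p-2\e}.
\end{equation}
There exists $R_0$ such that $|Y_1^+|\leq R_0$ with probability at least $1/2$ from any state. So we may assume that $|y^+|\leq R_0$. Write $\check V=D(\cdot,0)$.

If $\check V(y^-)\leq\e L$, we apply Lemma \ref{lower} to a minimizer $b$ in (\ref{defp}). As $Lb+\B\subset\partial_R$ and $D(y^-,Lb)\leq(\e+p)L$, we obtain (\ref{hit}).

If $\check V(y^-)>\e L$, we apply Proposition \ref{upper} with $W=-\check V$, $\beta=1/2$ and $\gamma=\e/2$:
$$\E_y\big(e^{-\check V(Y^-_n)/2};\ n\leq\tau_{\mathcal D}\big)\leq Ce^{-\e L/2-\lambda n}.$$
Since $\check V(Y_n^-)\leq CL$, this gives $\p_y(\tau_{\mathcal D}\geq C'L)\to0$ for $C'$ large. Summing over $n$ also shows that the probability of leaving $\mathcal D$ at a point where $\check V\leq\e L/2$ is at most $Ce^{-\e L/4}$. For $K$ large, a state where $\check V>\e L/2$ lies in $\mathcal D\cup\partial_R$, because $|y^-|\leq L$. Thus $\tau_R\leq C'L$ with probability tending to $1$, uniformly in $y$, and (\ref{hit}) is proved.

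By Assumption \ref{B} $(iii)$, (\ref{hit}) also holds for $T^K$. Repeated trials then give $\sup_x\E_x(T^K)\leq CLK^{p+2\e}$.

The lower bound is obvious if $p=0$. Otherwise, $V(Y_n^-)\geq p(L-R)$ on $\{\tau_R=n\}$, and Corollary \ref{drift} yields
\begin{equation}\label{surv}
\p_y(T^K\leq n)\leq\p_y(\tau_R\leq n)\leq C(n+1)e^{C|y|}K^{-\beta p}.
\end{equation}
We conclude by taking $\beta$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii) and (iii)]
Let $n_K=\lceil(\log K)^2\rceil$. For $K$ large, all states $x$ and all $M>0$,
\begin{equation}\label{tight}
\p_x(|Y_{n_K}|>M)\leq Ce^{-cM}+C\,\p_x(T^K\leq n_K+1).
\end{equation}
Indeed, the last term bounds $\p_x(\tau_R\leq n_K)$ by Assumption \ref{B} $(iii)$. On $\{\tau_R>n_K\}$, we use Corollary \ref{drift} from time $1$, together with $V(Y_1^-)\leq C\log K$ and the coming down from infinity.

We now check that the initial state is forgotten. Let
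$$\Delta(M)=\lim_{n\to\infty}\limsup_{K\to\infty}\sup_{|y|,|y'|\leq M}\|\p_y(Y_n\in\cdot)-\p_{y'}(Y_n\in\cdot)\|_{TV}.$$
By Corollary \ref{drift} for $K=\infty$, the positivity of $q$ and (\ref{weak}), there exists $c>0$ with the following property. For each $M$, there is an $n$ such that $\inf_{|y|\leq M}\p_y(Y_n\in\B)\geq c$ for $K$ large. By Assumption \ref{B} $(iv)$, the laws at time $n+1$ then share a fixed mass $c'>0$, and by (\ref{weak}) they are asymptotically tight. Hence $\Delta(M)\leq(1-c')\sup_{M'}\Delta(M')$, and $\Delta=0$.

Fix a convergent sequence $x^K$ and set $u_K(n)=\p_{x^K}(T^K>n)$. From $\Delta=0$ and (\ref{surv}), we get for each $M$
\begin{equation}\label{forget}
\sup_{|y|\leq M}\ \sup_{n\geq0}\ |\p_y(T^K>n)-u_K(n)|\longrightarrow0 .
\end{equation}
Up to time $2n_K$, the chain survives with probability tending to $1$ and its marginals are tight, by (\ref{surv}) and Corollary \ref{drift}. So (\ref{forget}) gives $u_K(n+n')=u_K(n')+o(1)$, uniformly in $n\leq2n_K$ and $n'\geq0$. Applying (\ref{tight}) at time $n-n_K$, we deduce that $\p_{x^K}(T^K>n,\ |Y_n|>M)\leq Ce^{-cM}+o(1)$ uniformly in $n\geq n_K$. Using (\ref{forget}) again,
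$$\sup_{n,n'\geq0}|u_K(n+n')-u_K(n)u_K(n')|\longrightarrow0 .$$
Let $b_K$ be the first $n$ such that $u_K(n)\leq1/e$. Then $u_K(b_K)\to1/e$, so $u_K(\lfloor tb_K\rfloor)\to e^{-t}$ for all rational $t>0$. Together with $(i)$ and (\ref{forget}), this proves $(ii)$.

For $(iii)$, the bound on $\E_{\nu_K}(T^K)$ gives $\lambda_K\geq K^{-p-o(1)}$. Let $n=\lfloor K^{p-\e}\rfloor$ with $\e\in(0,p)$. By (\ref{surv}), Corollary \ref{drift} at time $n-1$ and (\ref{weak}), we have $\inf_{y\in\B}\p_y(T^K>n,\ Y_n\in\B)\geq c$. Integrating with respect to $\nu_K$ gives $e^{-\lambda_Kn}\geq c$, so $\lambda_K\leq CK^{-p+\e}$. Then $\lambda_Kn_K\to0$, and (\ref{tight}) shows that $\nu_K$ is tight on $(0,\infty)^d$. By (\ref{weak}), its limit points are invariant for $X$, hence equal to $\pi$.
\end{proof}

\section{Competitive processes in random environment}\label{comp}

\subsection{Examples}

\noindent\emph{Feller diffusions in Brownian environment.} We consider (\ref{LV}) with $r-Ax$ replaced by a function $f\in\mathcal C^\infty(E,\R^d)$ such that
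\begin{equation}\label{hypf}
-C(1+|x|)\leq f_i(x)\leq C-cx_i .
\end{equation}
Here $\Sigma$ is positive definite, $\sigma_i>0$, and $B$ is a standard Brownian motion independent of $\xi$. The equation has a unique strong solution by the Yamada-Watanabe argument. We observe it at integer times, which changes $T^K$ by less than $1$.

\medskip\noindent\emph{Individual-based models.} Given $X^K_n=x$ and a new environment $\xi$, the numbers of individuals $KX^{K,(i)}_{n+1}$ are independent Poisson variables with means $Kx_ig_i(x)e^{\xi_i}$. The environments are i.i.d., with a positive continuous density $\varphi$ and all exponential moments. The function $g$ is continuous and satisfies $c(1+|x|)^{-C}\leq g_i(x)\leq C/(1+x_i)$.

\begin{prop}
Both models satisfy Assumptions \ref{A} and \ref{B}.
\end{prop}

\begin{proof}
We begin with the diffusion, for $K\in[1,\infty]$. For $k\geq2$, It\^o's formula and Jensen's inequality show that $t\mapsto\E((X^{(i)}_t)^k)$ is a subsolution of $z'=C-cz^{1+1/k}$. This flow comes down from infinity, which bounds the moments of $X_1$ uniformly in $x$ and $K$. Next,
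$$d\log(1+X^{(i)}_t)\leq(C-cX^{(i)}_t)dt+dM_t,$$
where $M$ is a continuous martingale with $d\langle M\rangle_t\leq Cdt$. Hence $\int_0^1X^{(i)}_tdt\leq C(1+\rho(x)+|M_1|)$. The martingale part of $\log(X^{(i)}+1/K)$ also has a bracket bounded by $Ct$, and its drift is bounded by $C(1+|X_t|)$. The same holds for the solution of
$$dS^{(i)}_t=\big(f_i(xe^{S_t})-\Sigma_{ii}/2\big)dt+d\xi^{(i)}_t .$$
This gives the exponential moments of the increments.

The density of $S_t$ solves a uniformly parabolic equation with smooth coefficients. It is positive, and interior estimates make it locally equicontinuous at $t=1$ for bounded $x$. As the law of $S_1$ is weakly continuous in $x$, the function $q$ is continuous. The ratios $X^{(i)}_t/x_i^K$ solve the equation of $e^{S^{(i)}_t}$ with an additional noise of order $(Kx_i^K)^{-1/2}$, so Assumption \ref{B} $(i)$ follows from localization and Gronwall's lemma. Point $(iv)$ is the usual lower bound for the killed heat kernel, since the coefficients are smooth and elliptic on compact subsets of $(0,\infty)^d$, uniformly in $K$.

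For $(iii)$, let $G_t=Ct+\xi^{(i)}_t-\Sigma_{ii}t/2$, with $C$ as in (\ref{hypf}), and $v_t=\big(\e+\frac{\sigma_i^2}2\int_t^1e^{-G_s}ds\big)^{-1}$. Given $\xi$, the process $\exp(-v_tKX^{(i)}_te^{-G_t})$ is a submartingale. Letting $\e\to0$, we get
$$\p_x(X^{(i)}_1=0)\geq\E\exp\Big(-\frac{2Kx_i}{\sigma_i^2\int_0^1e^{-G_s}ds}\Big).$$

For the second model, $q(x,z)=\varphi(z-\log g(x))$, and Assumption \ref{B} $(i)$ and $(iii)$ are immediate. The moment bounds follow from $\E((1+N)^{\pm k})\leq C(1+z)^{\pm k}$, valid for a Poisson variable $N$ with mean $z$. Finally, for $y\in\B$, the vector of Poisson means has density at least $cK^{-d}$ on $[K/2,3K]^d$. As $\int_{K/2}^{3K}e^{-z}z^n/n!\,dz\geq1/2$ for $n\in[K,2K]$ and $K$ large, each integer point of $[K,2K]^d$ has probability at least $cK^{-d}$. This is $(iv)$.
\end{proof}

\subsection{The exponent of Lotka-Volterra diffusions}

We return to (\ref{LV}), where $A$ has non-negative entries and a positive diagonal. With $\mu_i=r_i-\Sigma_{ii}/2$, we set
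$$\psi(\theta)=\mu\cdot\theta+\tfrac12\theta\cdot\Sigma\theta,\qquad\psi^*(w)=\tfrac12(w-\mu)\cdot\Sigma^{-1}(w-\mu),\qquad I^0_J(v)=\min_{h\in\R^J_+}\psi^*(v+Ah).$$
By quadratic programming duality, the Legendre transform of $I^0_J$ at $\theta'\in\R^{J^c}$ is the minimum of $\psi(\theta)$ under the constraints $\theta_{J^c}=\theta'$ and $(A^*\theta)_J\geq0$. The counterpart of (\ref{defs}) is thus
$$s^0_J(v)=\max\{\theta\cdot v:\ \theta\in\R^d,\ \psi(\theta)\leq0,\ (A^*\theta)_J\geq0\}.$$
A matrix $M$ is called dissipative if $\Delta M+M^*\Delta$ is positive definite for some positive diagonal matrix $\Delta$. For matrices of size at most two, this means that the principal minors are positive. We write $A_{JJ}$ for the principal submatrix of $A$ indexed by $J$.

\begin{prop}\label{expl}
We have $I_J\geq I^0_J$. If $J=\varnothing$ or $A_{JJ}$ is dissipative, then $I_J=I^0_J$ and $s_J=s^0_J$.
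\end{prop}

\noindent When all the proper principal submatrices of $A$ are dissipative, $p$ is thus computed from one ellipsoid and $d$ half-spaces. No condition is needed for two species.

\begin{cor}\label{cor2}
For $d=2$, the exponent $p$ is given by (\ref{two}).
\end{cor}

\noindent The last two vectors in (\ref{two}) correspond to the exclusion of one species by the other. The first two correspond to a crash in which competition plays no role. For instance, let $\mu_1=\mu_2>0$, $A_{ii}=\Sigma_{ii}=1$, $A_{12}=A_{21}=a\in(0,1)$ and $\Sigma_{12}=\varrho$. Then
$$p=2\mu_1\min\Big\{1,\ \frac{1-a}{1-2a\varrho+a^2}\Big\},$$
and competition lowers the exponent if and only if $\varrho<(1+a)/2$.

\begin{proof}[Proof of Proposition \ref{expl}]
Under $\p^J_0$, we have $Y_t=\mu t+\xi_t-AU_t$ with $U_t=\int_0^tX_sds\in\R^J_+$. So $Y_n\in nv+\B$ forces $\mu+\xi_n/n$ to be within distance $1/n$ of $v+A\R^J_+$. The Gaussian tail bound gives $I_J\geq I^0_J$.

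Conversely, fix $h\in\R^J_+$ and use the Cameron-Martin formula to replace the drift $\mu$ by $w=v+Ah$. We claim that $Y_n/n\to v$ a.s.\ under the new law. This implies that $\p_0^J(|Y_n-nv|\leq\eta n)\geq e^{-n\psi^*(w)-o(n)}$ for every $\eta>0$, and Lemma \ref{face} then gives $I_J(v)\leq\psi^*(w)$.

Let $\omega_n=o(n)$ be the supremum on $[0,n]$ of the norm of the centered Brownian motion, and let $i\in J$. The drift of $Y^{(i)}$ is negative above a fixed level, so $Y^{(i)}\leq C+2\omega_n$ on $[0,n]$. For $s<t\leq n$, we split $[s,t]$ at the last time when $Y^{(i)}\geq0$. We use the equation of $Y^{(i)}$ before this time and the bound $X^{(i)}\leq1$ after it, and obtain
\begin{equation}\label{osc}
U^{(i)}_t-U^{(i)}_s\leq C(1+t-s+\omega_n).
\end{equation}
Hence the functions $t\mapsto(Y_{nt},U_{nt})/n$ are relatively compact on $[0,1]$, and their limit points $(y,u)$ are Lipschitz. They satisfy $y(t)=wt-Au(t)$ and $y_J\leq0$, and $u_i$ increases only when $y_i=0$. Thus $u_i'y_i'=0$ and $y'_J=A_{JJ}(h-u')$ almost everywhere, so that
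$$(h\cdot\Delta y_J)'=(h-u')\cdot\Delta A_{JJ}(h-u')\geq c|h-u'|^2 .$$
Since $h\cdot\Delta y_J$ is non-positive and starts from $0$, we get $u'=h$ and $y(1)=v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The right-hand side $\bar p$ of (\ref{two}) is the largest $t\geq0$ such that $\psi(-t\theta)\leq0$ for the four vectors $\theta$. Let $\bar\theta=(-A_{21}/A_{11},1)$, which satisfies $(A^*\bar\theta)_1=0$. The function $a\mapsto-\bar pa_2$ is admissible: use the vector $-\bar pe_2$ in $s^0_\varnothing$ and the vector $-\bar p\bar\theta$ in $s^0_{\{1\}}$. So $V(a)\geq\bar p|a_2|$. By symmetry, $p\geq\bar p$.

Now let $0<t<p$. We have $Y^{(2)}_1\leq Y^{(2)}_0+\mu_2+\xi^{(2)}_1$, and $x_2^{-t}$ is $\pi$-integrable. Stationarity therefore forces $\psi(-te_2)\leq0$. Moreover $t<s^0_{\{1\}}(-e_2)$, so there exists $\theta=(\theta_1,-t)$ with $\psi(\theta)\leq0$ and $\theta_1\geq tA_{21}/A_{11}$. The point $-t\bar\theta$ lies between $-te_2$ and $\theta$, so $\psi(-t\bar\theta)\leq0$. By symmetry, $t\leq\bar p$.
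\end{proof}

\section{Large deviations of reflected Brownian motions}\label{refl}

We keep the notation $\psi,\psi^*,I^0_J,s^0_J$, with $\Sigma$ positive definite. The matrix $A$ is now only assumed to be completely-$\mathcal S$. By \cite[Section 3.9]{CPS}, this means that
\begin{equation}\label{CS}
\text{for any non-zero } h\geq0,\text{ there exists } i\text{ such that } h_i(Ah)_i>0 .
\end{equation}
The reflected Brownian motion in $O$ is the solution of
$$Y_t=y+\mu t+\xi_t-AU_t\in O,$$
where $U$ is adapted, continuous and non-decreasing, $U_0=0$, and $U^{(i)}$ increases only when $Y^{(i)}=0$. The usual convention is to consider $-Y$. The solutions with $\xi=0$ are called fluid paths, and we say that the process is fluid stable if they all tend to $0$. We use the following known results.
\begin{itemize}
\item[(R1)] The pair $(Y,U)$ exists, is unique in law, and $Y$ is a Markov process \cite{TW}.
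\item[(R2)] The process $Y$ spends zero time on the boundary, and $dU$ does not charge the times when two coordinates of $Y$ vanish \cite{RW}.
\item[(R3)] On any interval, the oscillations of $Y$ and $U$ are at most a constant times that of the driving path, which may be any continuous function \cite{BEK}.
\item[(R4)] A fluid stable process is positive recurrent \cite{DW}, and its stationary law has a finite exponential moment \cite{BuL}.
\item[(R5)] If $Y$ is positive recurrent, then $A$ is invertible and $A^{-1}\mu>0$. If moreover $d\leq3$, then $Y$ is fluid stable. See \cite{BDH} and the references there for $d\leq2$.
\end{itemize}
Let $V^0(a)$ be the infimum of $\int_0^T\psi^*(w'(t))dt$ over all $T$ and all absolutely continuous $w$ for which some reflected path $y=w-Au$ goes from $0$ to $a$ in time $T$. The conjecture of \cite{ADH} is that, under the stationary law $\pi$, $Y_0/L$ satisfies a large deviation principle with speed $L$ and rate function $V^0$.

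\begin{thm}\label{rbm}
(i) If $\pi$ has a finite exponential moment, then $Y_0/L$ satisfies a large deviation principle on $O$ with speed $L$. Its rate function $V$ is given by (\ref{defp}) and $V\geq V^0$.\\
(ii) If in addition the proper principal submatrices of $A$ are dissipative, then $V=V^0$.\\
(iii) If $d\leq3$, the principle holds with rate function $V^0$ for every positive recurrent process.\\
(iv) For any $d\geq4$, there is a fluid stable process for which $V\neq V^0$.
\end{thm}

\subsection{Proofs of (i) and (ii)}

We allow initial states $y\in[-\infty,0]^d$. If $J$ is the set of finite coordinates, we reflect only those coordinates and consider $S_t=\mu t+\xi_t-AU_t$ with $U_t\in\R^J_+$. Its law is unique. Indeed, by (R1), a Cameron-Martin shift of the part of $\xi$ which is orthogonal to $\xi_J$ does not change the law of $(Y_J,U)$, so this part is independent of $(Y_J,U)$. Uniqueness and the tightness given by (R3) show that the law of $S$ is continuous in $y\in[-\infty,0]^d$.

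Away from the boundary, the law of $S_t$ solves a heat equation with constant coefficients. For $y<0$, it thus has a positive density there, which is jointly continuous by interior estimates. Moreover $Y_1$ does not charge the boundary. To check this, we may take $\mu=0$ by Girsanov's theorem. For fixed $t$, scaling and (R2) show that $Y_t$ does not charge the boundary for almost every initial state. We then apply the Markov property at a time $s<1$ when the law of $Y_s$ is absolutely continuous, which exists by (R2).

By Dini's theorem, $\sup_y\p_y(\max_iY_1^{(i)}\geq-\e)\to0$ as $\e\to0$. Choose $\e_j\downarrow0$ in $(0,1)$ such that this supremum is at most $e^{-j^2}$ for $\e=\e_j$. Let $g$ be an increasing diffeomorphism from $(-\infty,0)$ onto $\R$, equal to the identity on $(-\infty,-1]$, with $g(-\e_j)=j$ for $j\geq1$. The chain $X_n=\exp(g(Y_n))$ satisfies Assumption \ref{A} $(i)$ and $(ii)$ by construction, and $(iii)$ by (R3). Since $|g(y)^--y|\leq1$, Theorem \ref{stat} gives the large deviation principle.

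The proof of Proposition \ref{expl} applies to this chain, with (R3) in place of (\ref{osc}). The map $g$ is harmless there, because $\p(\rho(X_n)>\eta n)$ decays faster than any exponential. A polygonal line with minimizers $h$ in $I_J^0$ is a reflected path, so $I_J\geq I^0_J$ gives $V\geq V^0$.

Conversely, $V\leq V^0$ as soon as
\begin{equation}\label{sub}
V(b)-V(a)\leq s^0_J(b-a)\qquad\text{for all } J\text{ and all } a,b\in O_J .
\end{equation}
Indeed, a reflected path $y=w-Au$ is absolutely continuous by (R3), and so is $u$. For almost every $t$, with $J=\{i:y_i(t)=0\}$, we have $y'_J(t)=0$ and $u'(t)\in\R^J_+$. So (\ref{sub}) gives $V(y)'\leq s^0_J(y')\leq I^0_J(y')\leq\psi^*(w')$. Condition (\ref{sub}) is trivial for $J=\{1,\dots,d\}$, and it holds whenever $s_J=s_J^0$. This proves $(ii)$.\qed

\subsection{Proof of (iii)}

By (R4) and (R5), part $(i)$ applies and we need only check (\ref{sub}). Up to a permutation, the only case not covered by Proposition \ref{expl} is $d=3$, $J=\{1,2\}$ and $\det A_{JJ}\leq0$. The face $O_J$ is then a half-line, and it is enough to prove that $V(-e_3)\leq s^0_J(-e_3)$. Let $h^*=A^{-1}\mu>0$.

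We first show that $\det A>0$. Consider $F(z)=Az^++z^-$. If $F(z)=\mu$, then $t\mapsto tz^-$ is a fluid path, so $z^-=0$ and $z=h^*$. The degree of $F$ is therefore the sign of $\det A$. By (\ref{CS}), the homogeneous maps $z\mapsto(1-t)F(z)+tz$, $t\in[0,1]$, vanish only at $0$. So this degree is $1$.

Let $\theta$ maximize $-\theta_3$ under the constraints $\psi(\theta)\leq0$, $(A^*\theta)_1\geq0$ and $(A^*\theta)_2\geq0$. Suppose that the last two constraints are both active, so that $A^*\theta=te_3$. Then $th^*_3=\mu\cdot\theta\leq0$ and
$$\theta_3=t\,\frac{\det A_{JJ}}{\det A}\geq0 ,$$
so the maximum is $0$. Any $\theta'$ with $\mu\cdot\theta'<0$ and $(A^*\theta')_J\geq0$ has a positive multiple which meets the constraints, and thus $\theta'_3\geq0$. Such vectors exist since $h^*_3>0$, so this extends to $\mu\cdot\theta'\leq0$. By Farkas' lemma, $-e_3=\nu\mu-Ah$ for some $\nu\geq0$ and $h\in\R^J_+$. If $\nu>0$, this gives a divergent fluid path, and $\nu=0$ contradicts (\ref{CS}).

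One of the two constraints, say the second, is thus inactive. By convexity it can be removed, and
$$s^0_J(-e_3)=s^0_{\{1\}}(-e_3)=s_{\{1\}}(-e_3)\geq V(-e_3).$$
This proves $(iii)$.\qed

\subsection{Proof of (iv)}

Bramson \cite{Br} discovered that a reflected Brownian motion may be unable to follow some of its fluid paths. We exploit the same phenomenon for a path of positive cost. It is enough to treat $d=4$, since independent coordinates can be added. Let
$$A=\begin{pmatrix}1&2&1&0\\2&1&0&0\\0&2&1&0\\0&1&0&1\end{pmatrix},\qquad\mu=\begin{pmatrix}7\\3\\6\\5\end{pmatrix},\qquad z=\begin{pmatrix}3\\3\\2\\0\end{pmatrix},\qquad\Sigma=zz^*+\frac1{30}\,\mathrm{Id}.$$
Consider the first three coordinates of a fluid path, at a time of differentiability when they do not all vanish. The set of those which vanish cannot be $\{1,2\}$, as this would require $u_1'=-1/3$. In the other cases their velocity is one of
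$$(7,3,6),\quad(0,-11,6),\quad(1,0,0),\quad(1,3,0),\quad(0,1,0).$$
So $y_1+y_2+2y_3$ increases at speed at least $1$ until it reaches $0$, where it stays. From then on, $(u_1',u_2',u_3')=(1,1,4)$ and $y_4$ increases to $0$ at speed $4$. The process is thus fluid stable.

The driving velocity $w'=\mu+8z$ and the pushing rate $u'=(9,9,4,0)$ produce the reflected path $y(t)=-4te_4$. Since $\psi^*(w')=32\,z\cdot\Sigma^{-1}z\leq32$, we get $V^0(-e_4)\leq8$.

Now let $Z=Y^{(2)}-Y^{(1)}$, which satisfies
$$dZ_t=-4dt+d(\xi^{(2)}_t-\xi^{(1)}_t)-dU^{(1)}_t+dU^{(2)}_t+dU^{(3)}_t .$$
The measure $dU^{(1)}$ is carried by $\{Z\leq0\}$ and, by (R2), $dU^{(2)}$ is carried by $\{Z>0\}$. Tanaka's formula then shows that $G=-Y^{(4)}-Z^+$ satisfies
$$dG_t\leq-dt+dM_t+dU^{(4)}_t,\qquad dM_t=-d\xi^{(4)}_t-\mathbf 1_{\{Z_t>0\}}d(\xi^{(2)}_t-\xi^{(1)}_t),$$
where $d\langle M\rangle_t\leq dt/10$. As $G\leq0$ whenever $Y^{(4)}=0$,
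$$G_t\leq\max\Big\{G_0+M_t-t,\ \sup_{s\leq t}\big(M_t-M_s-(t-s)\big)\Big\}.$$
We split the supremum according to the integer part $j$ of $t-s$. Exponential martingales bound its exponential moment of order $10$ by $C\sum_{j\geq0}e^{5j-10j}$. Letting $t\to\infty$ under the stationary law gives $\pi(G\geq L)\leq Ce^{-10L}$. The lower bound in $(i)$, applied to small neighborhoods of $-e_4$, yields
$$V(-e_4)\geq10>8\geq V^0(-e_4),$$
which completes the proof of Theorem \ref{rbm}.\qed

\begin{thebibliography}{99}

\bibitem{ADH} F. Avram, J. G. Dai and J. J. Hasenbein. Explicit solutions for variational problems in the quadrant. \emph{Queueing Syst.} 37 (2001), 259--289.

\bibitem{B} V. Bansaye. Approximation of stochastic processes by non-expansive flows and coming down from infinity. \emph{Ann. Appl. Probab.} 29 (2019), 2374--2438.

\bibitem{BL} M. Bena\"im and C. Lobry. Lotka-Volterra with randomly fluctuating environments or ``how switching between beneficial environments can make survival harder''. \emph{Ann. Appl. Probab.} 26 (2016), 3754--3785.

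\bibitem{BEK} A. Bernard and A. El Kharroubi. R\'egulations d\'eterministes et stochastiques dans le premier ``orthant'' de $\R^n$. \emph{Stochastics Stochastics Rep.} 34 (1991), 149--167.

\bibitem{Br} M. Bramson. A positive recurrent reflecting Brownian motion with divergent fluid path. \emph{Ann. Appl. Probab.} 21 (2011), 951--986.

\bibitem{BDH} M. Bramson, J. G. Dai and J. M. Harrison. Positive recurrence of reflecting Brownian motion in three dimensions. \emph{Ann. Appl. Probab.} 20 (2010), 753--783.

\bibitem{BuL} A. Budhiraja and C. Lee. Long time asymptotics for constrained diffusions in polyhedral domains. \emph{Stochastic Process. Appl.} 117 (2007), 1014--1036.

\bibitem{CCM} J.-R. Chazottes, P. Collet and S. M\'el\'eard. On time scales and quasi-stationary distributions for multitype birth-and-death processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019), 2249--2294.

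\bibitem{CPS} R. W. Cottle, J.-S. Pang and R. E. Stone. \emph{The Linear Complementarity Problem}. Academic Press, 1992.

\bibitem{DM} J. G. Dai and M. Miyazawa. Reflecting Brownian motion in two dimensions: exact asymptotics for the stationary distribution. \emph{Stoch. Syst.} 1 (2011), 146--208.

\bibitem{DE} P. Dupuis and R. S. Ellis. The large deviation principle for a general class of queueing systems I. \emph{Trans. Amer. Math. Soc.} 347 (1995), 2689--2751.

\bibitem{DR} P. Dupuis and K. Ramanan. A time-reversed representation for the tail probabilities of stationary reflected Brownian motion. \emph{Stochastic Process. Appl.} 98 (2002), 253--287.

\bibitem{DW} P. Dupuis and R. J. Williams. Lyapunov functions for semimartingale reflecting Brownian motions. \emph{Ann. Probab.} 22 (1994), 680--702.

\bibitem{FS} M. Faure and S. J. Schreiber. Quasi-stationary distributions for randomly perturbed dynamical systems. \emph{Ann. Appl. Probab.} 24 (2014), 553--598.

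\bibitem{HN} A. Hening and D. H. Nguyen. Coexistence and extinction for stochastic Kolmogorov systems. \emph{Ann. Appl. Probab.} 28 (2018), 1893--1942.

\bibitem{HQSY} A. Hening, W. Qi, Z. Shen and Y. Yi. Population dynamics under demographic and environmental stochasticity. \emph{Ann. Appl. Probab.} 34 (2024).

\bibitem{IR} I. Ignatiouk-Robert. Sample path large deviations and convergence parameters. \emph{Ann. Appl. Probab.} 11 (2001), 1292--1329.

\bibitem{Ishii} H. Ishii. A simple, direct proof of uniqueness for solutions of the Hamilton-Jacobi equations of eikonal type. \emph{Proc. Amer. Math. Soc.} 100 (1987), 247--251.

\bibitem{Lande} R. Lande. Risks of population extinction from demographic and environmental stochasticity and random catastrophes. \emph{Amer. Nat.} 142 (1993), 911--927.

\bibitem{Leigh} E. G. Leigh. The average lifetime of a population in a varying environment. \emph{J. Theoret. Biol.} 90 (1981), 213--239.

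\bibitem{LP} H. Leman and J. C. Pardo. Extinction time of logistic branching processes in a Brownian environment. arXiv:1906.01395.

\bibitem{Maj} K. Majewski. Large deviations of the steady-state distribution of reflected processes with applications to queueing systems. \emph{Queueing Syst.} 29 (1998), 351--381.

\bibitem{OO} N. O'Connell and J. Ortmann. Product-form invariant measures for Brownian motion with drift satisfying a skew-symmetry type condition. \emph{ALEA} 11 (2014), 307--329.

\bibitem{PS} A. Prodhomme and E. Strickler. Large population asymptotics for a multitype stochastic SIS epidemic model in randomly switching environment. \emph{Ann. Appl. Probab.} 34 (2024).

\bibitem{RW} M. I. Reiman and R. J. Williams. A boundary property of semimartingale reflecting Brownian motions. \emph{Probab. Theory Related Fields} 77 (1988), 87--97.

\bibitem{Sch} S. J. Schreiber. Coexistence in the face of uncertainty. In \emph{Recent Progress and Modern Challenges in Applied Mathematics, Modeling and Computational Science}, Fields Inst. Commun. 79, Springer, 2017.

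\bibitem{SBA} S. J. Schreiber, M. Bena\"im and K. A. S. Atchad\'e. Persistence in fluctuating environments. \emph{J. Math. Biol.} 62 (2011), 655--683.

\bibitem{TW} L. M. Taylor and R. J. Williams. Existence and uniqueness of semimartingale reflecting Brownian motions in an orthant. \emph{Probab. Theory Related Fields} 96 (1993), 283--317.

\end{thebibliography}
\end{document}
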